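\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\tX}{\widetilde X}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\hX}{\widehat X}

\title{Coherence and residual finiteness\\ in random 2-complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Y$ be the random $2$-complex on $n$ vertices that has all edges and
contains each triangle independently with probability $\frac cn$. The threshold
for collapsibility is $\gamma_2\simeq 2.455$, and the threshold for the top
homology is $c_2^*\simeq 2.754$. Below the first, $\pi_1(Y)$ is free. We show
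that the second is the sharp threshold for $\pi_1(Y)$ to be virtually
free-by-cyclic. For $c<c_2^*$ every finitely generated subgroup is quasiconvex,
and is either free or has first Betti number $\Omega(n^2)$. In particular the
group is coherent and left-orderable.
\\
We also prove that $\pi_1(Y)$ is virtually special, hence linear over $\Z$ and
residually finite, for all $c$ below an explicit constant $\hat c\simeq 2.823$.
For $c_2^*<c<\hat c$ it is incoherent.
\end{abstract}

\section{Introduction}

A graph collapses to a set of points exactly when its first homology vanishes,
and in the random graph $G(n,\frac cn)$ both properties are lost for good at
$c=1$. In random $2$-complexes the two analogous properties have different
thresholds. This paper asks what these thresholds mean for the fundamental
group.

Let $Y_2(n,p)$ be the Linial--Meshulam model \cite{LM}: a complex
$Y\in Y_2(n,p)$ has $n$ vertices, all $\binom n2$ edges, and each triangle
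independently with probability $p$. Throughout, $p=\frac cn$ with $c>0$ fixed,
and a.a.s.\ means with probability tending to $1$ as $n\to\infty$. For a set $S$
of triangles, $e(S)$ denotes the number of edges that they cover.

Aronshtam, Linial, {\L}uczak and Meshulam \cite{ALLM} showed that for
$c<\gamma_2\simeq2.455$ the only obstructions to collapsing $Y$ to a graph are
boundaries of tetrahedra. This constant is sharp \cite{AL16}. Homology appears
later. Let $t\in(0,1)$ solve $3(1-t)+(1+2t)\log t=0$ and let
$c_2^*=-\log t/(1-t)^2\simeq2.754$.

\begin{theorem}[Linial and Peled \cite{LP}; Aronshtam and Linial \cite{AL15}]
\label{hom}
If $c<c_2^*$ then a.a.s.\ $H_2(Y;\R)$ is generated by boundaries of tetrahedra,
so its dimension is $o(n^2)$. If $c>c_2^*$ then a.a.s.\ $Y$ contains a set $S$
of triangles with $|S|-e(S)=\Omega(n^2)$.
\end{theorem}

The group $\pi_1(Y)$ is a.a.s.\ hyperbolic, by Babson, Hoffman and Kahle
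\cite{BHK}, and of cohomological dimension at most $2$, by Costa and Farber
\cite{CF}. It acquires property (T) when $c$ reaches order $\log n$
\cite{HKP}. For constant $c$, Newman \cite{N} proved the following.

\begin{theorem}[Newman]
\label{newman}
A.a.s.\ $\pi_1(Y)$ is free if $c<\gamma_2$, and is not free if $c>c_2^*$.
\end{theorem}

Beyond $\gamma_2$ these results say little about the subgroups of $\pi_1(Y)$,
and they do not say whether it is residually finite. Our first result describes
the subgroups all the way up to the homological threshold.

\begin{theorem}
\label{subgroups}
For every $c<c_2^*$ there is an $\epsilon>0$ such that a.a.s.\ every finitely
generated subgroup $H\le\pi_1(Y)$ is quasiconvex, and either $H$ is free or
$\dim H_1(H;\Q)\ge\epsilon n^2$.
\end{theorem}

\noindent
{\bf Remark:} It follows that $\pi_1(Y)$ is \emph{coherent}, that is, all its
finitely generated subgroups are finitely presented. Every nontrivial finitely
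generated subgroup maps onto $\Z$, so $\pi_1(Y)$ is left-orderable \cite{BH}.
Every subgroup with fewer than $\epsilon n^2$ generators is free.

\medskip
We turn to finite quotients. A group is \emph{virtually special} if a subgroup
of finite index is the fundamental group of a compact special cube complex. A
virtually special hyperbolic group is linear over $\Z$, is residually finite,
and has separable quasiconvex subgroups \cite{HW08}. Let
$$\rho(c)=\frac{c-1}{2}+\frac{1-e^{-2c}}{4c}.$$
This function is increasing. Let $\hat c\simeq2.823$ be the solution of
$\rho(c)=1$, and note that $\hat c>c_2^*$.

\begin{theorem}
\label{special}
If $c<\hat c$ then a.a.s.\ $\pi_1(Y)$ is virtually special.
\end{theorem}

Together, the two theorems give $c_2^*$ a group theoretic meaning. A group is
\emph{free-by-cyclic} if it has a free normal subgroup, of any rank, with cyclic
quotient.

\begin{theorem}
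\label{threshold}
The following hold a.a.s.
\begin{enumerate}
\item[(i)] If $c<c_2^*$ then $\pi_1(Y)$ is coherent and virtually
free-by-cyclic.
\item[(ii)] If $c>c_2^*$ then $\pi_1(Y)$ is not virtually free-by-cyclic.
\item[(iii)] If $c_2^*<c<\hat c$ then $\pi_1(Y)$ is not coherent.
\end{enumerate}
\end{theorem}

\noindent
{\bf Remark:} The second assertion of (i), and (iii), use a recent theorem of
Fisher, Linton and S\'anchez-Peralta \cite{FLS}, stated below as Theorem
\ref{fls}. Theorems \ref{subgroups} and \ref{special} do not depend on it. We
do not decide coherence or residual finiteness for $c\ge\hat c$.

\medskip
Theorem \ref{subgroups} rests on a Hall type inequality between triangles and
edges. This inequality is a form of Wise's negative sectional curvature and
negative immersions \cite{W04,W22,LW}, and our use of it is close to the
perimeter method of McCammond and Wise \cite{MW}. Theorem \ref{special} is
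proved by constructing walls. For random groups this approach goes back to
Ollivier and Wise \cite{OW}, and Ashcroft \cite{As} has built walls from gluing
equations in the links. The walls used here are cut out by a random rule, and
$\rho(c)$ is the mean offspring of an associated branching process.

Section \ref{s:angles} assigns angles to $Y$ and records what they imply for
disk diagrams. Section \ref{s:hall} proves the Hall inequality, and Section
\ref{s:sub} deduces Theorem \ref{subgroups}. The walls are built in Section
\ref{s:wall}. Theorems \ref{special} and \ref{threshold} are proved in Section
\ref{s:thr}, and Section \ref{s:end} lists some open problems.

\section{Angles and Diagrams}
\label{s:angles}

In this section $c>0$ is arbitrary. A \emph{core} is a nonempty finite set of
triangles that covers no edge exactly once. A finite complex without a core
collapses to a graph. We use the case $d=2$ of \cite[Theorem 4.1]{ALLM}.

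\begin{theorem}[Aronshtam, Linial, {\L}uczak and Meshulam]
\label{cores}
There is a $\delta_0=\delta_0(c)>0$ such that a.a.s.\ every core in $Y$ with at
most $\delta_0n^2$ triangles contains the boundary of a tetrahedron.
\end{theorem}

Let $I(S)$ be the bipartite incidence graph between a set $S$ of triangles and
their edges. We call $S$ \emph{connected} if $I(S)$ is connected. The cycle rank
of $I(S)$ is then $r(S)=2|S|+1-e(S)$.

\begin{claim}
\label{s:claim}
There is an $a=a(c)\in(0,1)$ such that a.a.s.\ every connected set $S$ of at
most $L=\lfloor a\log n\rfloor$ triangles of $Y$ has at least $|S|$ vertices.
\end{claim}
\begin{proof}
Build $S$ one triangle at a time, attaching each to a side of an earlier one.
For $|S|=f$ there are at most $12^f$ patterns of attachment. The first triangle
contributes a factor $n^3p$ to the expected number of such sets. A later one
contributes at most $c$ if its third vertex is new, and at most $(f+2)p$ if it
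is old. If $S$ has fewer than $f$ vertices then at least three of the third
vertices are old. So the expectation is at most
$\sum_{f\le L}(24(c+1))^fn^2\bigl(\frac{f+2}{n}\bigr)^3$, which is $o(1)$ for
small $a$.
\end{proof}

In particular no two boundaries of tetrahedra share a triangle. Delete one
triangle from each of them and call the resulting complex $X$. A.a.s.\ only
$o(n)$ triangles are deleted, and $G=\pi_1(X)$ is equal to $\pi_1(Y)$. By
Theorem \ref{cores}, a connected set $S\subset X$ with $|S|\le L$ collapses to
a graph, so its Euler characteristic is at most $1$. With Claim \ref{s:claim}
this gives $e(S)\ge2|S|-1$, that is,
\begin{equation}
\label{rank}
r(S)\le2\qquad\text{for all connected $S\subset X$ with $|S|\le L$.}
\end{equation}
We assume from now on that these events hold. Fix a constant $K\ge20$ and let
$$g=\lfloor L/K\rfloor,\qquad \eta=4/g .$$
The value of $K$ matters only in Section \ref{s:hall}.

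The vertices of the link $\lk(v)$ are the edges of $X$ at $v$, and its edges
are the \emph{corners} of triangles at $v$. A cycle in $\lk(v)$ is a
\emph{wheel} with center $v$. We view it also as a set of triangles, and as the
cycle of $I(X)$ that passes through these triangles and their edges at $v$. A
wheel is \emph{short} if its length is less than $g$. The corners of a short
wheel at its center are \emph{short}, and a triangle with a short corner is
\emph{defective}.

\begin{claim}
\label{angles}
There are rational angles $\theta\ge\eta$ on the corners of $X$ such that every
cycle in every link has total angle at least $1$, and the angle sum
$\Theta(\sigma)$ of every triangle $\sigma$ is at most $0.49$. If $\sigma$ is
not defective then $\Theta(\sigma)=3\eta$.
\end{claim}
\begin{proof}
Suppose a triangle has short corners at $v$ and $w$, on short wheels $C$ and
$C'$. Then no third short wheel shares a triangle with $C\cup C'$. Otherwise,
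by (\ref{rank}), the three wheels would sum to zero in the mod $2$ cycle space
of $I(X)$. One of them has a center $u$ that is not a center of the other two.
For each triangle $uxy$ of this wheel, its incidences with $ux$ and $uy$ can be
cancelled only by wheels centered at $x$ and at $y$. This is possible for at
most one triangle, a contradiction.

So a triangle has at most two short corners. Call it \emph{shared} if it has
two. In the situation above, the shared triangles of $C$ lie in $C'$ and contain
$vw$, so there are at most two of them. If there are two, then $C$ and $C'$ do
not both have length $3$, as they would form the boundary of a tetrahedron.

Give angle $\eta$ to the corners that are not short, and angle $0.45$ to the
short corners of triangles that are not shared. A short corner of a shared
triangle gets $0.28$ if its wheel has length $3$ and contains two shared
triangles, and gets $0.2$ otherwise. Then $\Theta\le0.48+\eta\le0.49$. A short
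wheel has angle at least $\min\{0.2+0.9,\ 0.56+0.45\}>1$, and any other wheel
has angle at least $g\eta=4$.
\end{proof}

Here the angle $1$ stands for a full turn. Let $\tX$ be the universal cover of
$X$, and let $\Delta\to\tX$ be a disk diagram, possibly singular, with $|\Delta|$
triangles. It is \emph{reduced} if the two triangles at each interior edge have
distinct images. Pull the angles back to $\Delta$. For a vertex $v$ of $\Delta$
let $\kappa(v)$ be $1-\frac12\chi(\lk_\Delta(v))$ minus the total angle at $v$.
Euler's formula gives
\begin{equation}
\label{gb}
\sum_v\kappa(v)=1+\sum_{\sigma\in\Delta}\Bigl(\frac12-\Theta(\sigma)\Bigr)
\ge1+\frac{|\Delta|}{100}.
\end{equation}
If $\Delta$ is reduced, then the link of an interior vertex maps to a
non-backtracking closed walk. It has angle at least $1$, and so $\kappa\le0$. A
vertex that the boundary visits more than once has a disconnected link, and
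again $\kappa\le0$. Unless $\Delta$ is a point, $\kappa\le\frac12$ everywhere.
Hence $|\Delta|\le50|\partial\Delta|$, and $G$ is hyperbolic. The same count
excludes reduced spherical diagrams, so $X$ is aspherical. This is Gersten's
weight test \cite{Ge}, and it recovers the results of \cite{BHK,CF} in our range.

\medskip
An \emph{immersion} $Z\to X$ is a simplicial map that is injective on the star
of each vertex. Let $Z$ be connected and fix a lift $\tZ\to\tX$ to the universal
covers. Let $x,y$ be vertices of $\tZ$, and let $\beta$ be a path in $\tX$
between their images. Choose a path $\alpha$ from $x$ to $y$ in $\tZ$ and a disk
diagram $\Delta$ with boundary $\alpha\beta^{-1}$, minimizing first $|\Delta|$
and then $|\alpha|$. We call $\Delta$ a \emph{minimal diagram} for $\beta$. It
has the following properties.
\begin{enumerate}
\item[(D1)] $\Delta$ is reduced, and $\alpha$ does not backtrack at a leaf of
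$\Delta$.
\item[(D2)] No triangle of $\Delta$ with a side on $\alpha$ has the same image
as a triangle of $\tZ$ containing that edge of $\alpha$.
\item[(D3)] If $\tZ\to\tX$ is injective then $|\alpha|\le3|\Delta|+|\beta|$.
\end{enumerate}
Property (D1) is immediate from minimality and local injectivity. If (D2)
failed, we could push $\alpha$ across the triangle. For (D3), note that an edge
of $\alpha$ lying on no triangle is traversed a second time by the boundary. If
that traversal also belonged to $\alpha$, we could delete a closed subpath of
$\alpha$.

A \emph{chord} of $Z$ at a vertex $z$ with image $v$ is a nontrivial
non-backtracking walk in $\lk(v)$ that has both ends, but none of its edges, in
$\lk_Z(z)$. A path in $\tX$ is \emph{straight} if any two consecutive edges are
at distance at least $\lfloor g/3\rfloor$ in the link of their common vertex.

\begin{lemma}
\label{convex}
Suppose that every chord of $Z$ has angle at least $\frac12$. Then $\tZ\to\tX$
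is an undistorted embedding, and $\tZ$ contains every straight path with both
ends in $\tZ$.
\end{lemma}
\begin{proof}
Let $\Delta$ be a minimal diagram for $\beta$. Consider a boundary vertex that
is not on $\beta$ and is visited once. By (D1) its link is an arc. By (D2) the
first corner of this arc is not in the link of $\tZ$, so the arc begins with a
chord and $\kappa\le0$. Thus only the vertices of $\beta$ contribute positively
to (\ref{gb}).

If $\beta$ is trivial then $\Delta$ must be a point and $x=y$. So the map is an
embedding. In general $|\Delta|\le50|\beta|$, and (D3) gives
$|\alpha|\le151|\beta|$. If $\beta$ is straight then its inner vertices have
$\kappa\le0$, because $\lfloor g/3\rfloor\eta\ge1$. Then (\ref{gb}) forces
$\Delta$ to be a tree whose only leaves are the ends of $\beta$, and
$\beta=\alpha$.
\end{proof}

\section{The Number of Edges in a Set of Triangles}
\label{s:hall}

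Below the homological threshold, every set of triangles has substantially more
edges than triangles. The surplus is large enough to pay for the angles.

\begin{proposition}
\label{hall}
Let $c<c_2^*$. There are a choice of $K$ and a rational $\epsilon>0$, depending
only on $c$, such that a.a.s.\ every set $S$ of triangles of $X$ satisfies
\begin{equation}
\label{halleq}
e(S)\ge\sum_{\sigma\in S}\ell(\sigma),\qquad\text{where }
\ell(\sigma)=1+\Theta(\sigma)+\epsilon .
\end{equation}
\end{proposition}

The constants in the next three claims depend only on $c$, and not on $K$.

\begin{claim}
\label{links}
There are $M\ge2$ and $b>0$ such that a.a.s.\ the following holds for every
subgraph $\Lambda$ of girth at least $g$ in a link. If $\Lambda$ has $s$
vertices, then it has at most $Ms$ edges. If moreover $\Lambda$ has a vertex
cover of size at most $bn$, then it has at most $(1+\lambda)s$ edges, where
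$\lambda=\frac1{32M}$.
\end{claim}
\begin{proof}
Each link is a subgraph of a copy of $G(n-1,p)$. Let $\zeta>1$, and suppose that
$ecs\le2\zeta n$. The expected number of subgraphs of $G(n-1,p)$ with $s$
vertices and $\lceil\zeta s\rceil$ edges is at most
$$\Bigl[e\Bigl(\frac{ec}{2\zeta}\Bigr)^{\zeta}
\Bigl(\frac sn\Bigr)^{\zeta-1}\Bigr]^s .$$
Such a subgraph contains a cycle, so we only need $s\ge g$. For $\zeta=M$ large,
the sum over $g\le s\le n$ is $o(1/n)$. For $\zeta=1+\lambda$ and $b$ small, the
sum over $g\le s\le10bn$ is $o(1/n)$. Take a union bound over the $n$ links.

Now suppose that $\Lambda$ has a vertex cover $U$ with $|U|\le bn$, and more than
$(1+\lambda)s$ edges. Deleting vertices of degree at most $1$, we may assume
that all degrees are at least $2$. By the above, $\Lambda$ has more than
$10|U|$ vertices. But then $U$ and any $9|U|$ other vertices span at least
$18|U|$ edges, which has also been excluded.
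\end{proof}

\begin{claim}
\label{small}
Let $\delta=b^2/6$. A.a.s.\ every set $S$ of at most $\delta n^2$ non-defective
triangles of $X$ satisfies $e(S)\ge(1+\frac1{12M})|S|$.
\end{claim}
\begin{proof}
The links of $S$ have girth at least $g$. Call a vertex \emph{heavy} if it lies
in more than $bn$ edges of $S$, and \emph{light} otherwise. There are at most
$6\delta n^2/(bn)=bn$ heavy vertices. Let $T_i$ and $E_i$ count the triangles
and edges of $S$ with exactly $i$ heavy vertices. We apply Claim \ref{links}
three times: to the links of light vertices; to the corners at heavy vertices in
triangles that have a second heavy vertex; and to the links of heavy vertices.
Summing over the vertices gives
\begin{align*}
3T_0+2T_1+T_2&\le(1+\lambda)(2E_0+E_1),\\
2T_2+3T_3&\le(1+\lambda)(E_1+2E_2),\\
T_1&\le M(E_1+2E_2).
\end{align*}
Add these with weights $\frac12$, $\frac38$ and $\frac1{8M}$. The result implies
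$(1+\frac1{8M})|S|\le(1+\lambda)e(S)$, and the claim follows.
\end{proof}

\begin{claim}
\label{large}
Let $c<c_2^*$. There is a $\nu>0$ such that a.a.s.\ every set $S$ of at least
$\delta n^2$ triangles of $Y$ satisfies $e(S)\ge(1+\nu)|S|$.
\end{claim}
\begin{proof}
A fixed graph with fewer than $\xi n^3$ triangles contains $\delta n^2$
triangles of $Y$ with probability at most $(ec\xi/\delta)^{\delta n^2}$. For
small $\xi>0$ this beats the number $2^{\binom n2}$ of graphs. So a.a.s.\ the
edges of every $S$ as in the claim span at least $\xi n^3$ triangles of the
complete graph. Also $Y$ has a.a.s.\ at most $cn^2$ triangles.

Fix $c'\in(c,c_2^*)$ and let $\nu=(c'-c)\xi/(4c)$. Suppose that $Y$ has the two
properties above, and that some $S$ violates the claim. Add triangles
independently to $Y$ to obtain $Y'\in Y_2(n,\frac{c'}n)$. With probability
$1-o(1)$ at least $(c'-c)\xi n^2/2$ of the new triangles have all their sides
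among the edges of $S$. Together with $S$ they form a set whose triangles
outnumber its edges by at least $(c'-c)\xi n^2/4$. Then
$\dim H_2(Y';\R)=\Omega(n^2)$. By Theorem \ref{hom} this has probability $o(1)$.
\end{proof}

\noindent
{\bf Proof of Proposition \ref{hall}:} We may assume that
$\nu\le\frac1{12M}$. Take $K\ge100/\nu$ and a rational
$0<\epsilon\le\nu/4$. It suffices to treat connected $S$.

Let $|S|\le L$. Then $e(S)\ge2|S|-1$ by (\ref{rank}), and $e(S)\ge2|S|$ if
$|S|\le3$. So $e(S)\ge\frac74|S|$, while $\ell(\sigma)\le1.49+\epsilon<\frac74$.

Let $|S|>L$. Consider a connected set of at most $L/2$ triangles. By
(\ref{rank}), the short wheels that share a triangle with it span a subspace of
dimension at most $2$ in the cycle space of $I(X)$. They are therefore covered
by two of them, and the set has at most $2g$ defective triangles. By cutting a
tour around a spanning tree into pieces, we can cover $S$ with at most $6|S|/L$
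such sets. Hence at most $12|S|/K$ triangles of $S$ are defective. Applying
Claim \ref{small} or Claim \ref{large} to the other triangles,
$$e(S)\ge(1+\nu)\Bigl(1-\frac{12}K\Bigr)|S|\ge
\Bigl(1+\epsilon+3\eta+\frac6K\Bigr)|S|\ge\sum_{\sigma\in S}\ell(\sigma).
\eqno\Box$$

\section{The Subgroups Below the Threshold}
\label{s:sub}

Assume (\ref{halleq}). By the weighted form of Hall's theorem, each triangle
$\sigma$ of $X$ can divide the amount $\ell(\sigma)$ among its three sides so
that no edge receives more than $1$. We call this the \emph{basic division}. An
immersion is injective on the triangles at each edge, so the basic division
pulls back to every immersed complex. Hence every finite complex $Z$ immersed in
$X$, with $f_1(Z)$ edges, satisfies
\begin{equation}
\label{psi}
\Psi(Z):=f_1(Z)-\sum_{\sigma\in Z}\ell(\sigma)\ge0 .
\end{equation}

\noindent
{\bf Proof of Theorem \ref{subgroups}:} Let $H\le G$ be finitely generated and
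let $\hX=\tX/H$. Choose a finite connected $Z_0\subset\hX$ that carries
generators of $H$. The values of $\Psi$ have a common denominator. So among the
finite subcomplexes of $\hX$ containing $Z_0$ there is one, $Z$, that minimizes
$\Psi$. (This choice imitates Hrushovski's self-sufficient closure.) By
(\ref{psi}) we may discard the components that miss $Z_0$, so $Z$ is connected.

By minimality, any finite set $S$ of triangles of $\hX$ outside $Z$ has at least
$\sum_{\sigma\in S}\ell(\sigma)$ edges outside $Z$. By Hall's theorem the
triangles of such a set can divide their amounts among their sides
\emph{outside} $Z$, again with no edge receiving more than $1$.

Let $\Delta$ be a minimal diagram for a path $\beta$ between the images of two
vertices of $\tZ$, and project it to $\hX$. Use the basic division for the
triangles that land in $Z$, and the new division for those that do not. Each
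edge receives from only one of the two divisions. Since $\Delta$ is reduced, no
edge of $\Delta$ receives more than $1$. An edge on $\alpha$ receives nothing,
since it lands in $Z$ and by (D2) its triangles do not. Let $V^\circ$ and
$E^\circ$ be the numbers of interior vertices and interior edges of $\Delta$.
Then
$$\sum_{\sigma\in\Delta}\ell(\sigma)\le E^\circ+|\beta| .$$
Euler's formula gives $E^\circ\le V^\circ+|\Delta|$. Each interior vertex has
angle at least $1$, so $V^\circ\le\sum_{\sigma\in\Delta}\Theta(\sigma)$.
Combining the three inequalities,
$$\epsilon|\Delta|\le|\beta| .$$
If $\beta$ is trivial then $\Delta$ is a tree, and by (D1) it is a point. So
$\tZ\to\tX$ is injective and $\pi_1(Z)=H$. By (D3),
$|\alpha|\le(1+3/\epsilon)|\beta|$ for every $\beta$. Thus $H$ is undistorted in
the hyperbolic group $G$, and so it is quasiconvex.

Suppose that $H$ is not free. Then $Z$ collapses to a connected complex whose
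triangles form a core. Let $Q$ be the subcomplex generated by this core, so
that $\chi(Z)\le\chi(Q)$. Every link of $Q$ contains a cycle, so $Q$ has at most
$\sum_{\sigma\in Q}\Theta(\sigma)$ vertices. By (\ref{psi}),
$$\chi(Q)\le-\epsilon f_2(Q),$$
where $f_2(Q)$ is the number of triangles of $Q$. The image of $Q$ in $X$ is a
core, so $f_2(Q)\ge\delta_0n^2$ by Theorem \ref{cores}. Therefore
$\dim H_1(H;\Q)\ge1-\chi(Z)\ge\epsilon\delta_0n^2$. \hfill$\Box$

\section{The Random Wall Process}
\label{s:wall}

In this section $c<\hat c$. A \emph{wall} is the set of edges that join the two
parts of a partition of the vertices of $\tX$. Our walls are traced by trees
that run through triangles, cutting off one corner of each. We first set aside
some places for them to avoid.

A \emph{gallery} of length $m$ is a non-backtracking walk in $I(X)$ that starts
and ends at edges of $X$ and passes through $m$ triangles.

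\begin{claim}
\label{blocked}
There is a set $B$ of triangles of $X$ that contains all short wheels and no
core, and that contains the triangles of every gallery of length at most $g$
whose two end edges are covered by $B$.
\end{claim}
\begin{proof}
Add the short wheels one at a time. Then add galleries of the stated kind, one
at a time, for as long as one of them is not contained in the current set. We
show that each component $C$ always satisfies $1\le r(C)\le2$ and
$|C|\le(2r(C)-1)g$.

Consider a step that adds something new. The added wheel or gallery, together
with up to three components that it touches, is a connected set of at most
$10g\le L$ triangles. By (\ref{rank}) the ranks of the touched components sum to
at most $2$. If none is touched, the new component is a short wheel. If one is
touched, a new cycle is created, so its rank goes from $1$ to $2$. If two are
touched, both have rank $1$ and the union has rank $2$. In each case the bound
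is preserved. So all components have at most $3g$ triangles, and by Theorem
\ref{cores} there is no core in $B$.
\end{proof}

Call an edge of $X$ \emph{blocked} if $B$ covers it, and \emph{open} otherwise.
A triangle with exactly one blocked side is \emph{forced}. We need three facts.
\begin{enumerate}
\item[(B1)] A triangle with two blocked sides belongs to $B$.
\item[(B2)] An open edge lies on no cycle of length less than $g$ in a link of
$X$, or even in a link of $Y$.
\item[(B3)] On a path of length at most $g/2$ in a link, all of whose vertices
are open, at most two vertices are sides of forced triangles.
\end{enumerate}
Fact (B1) is the case of galleries of length $1$. For (B2) in $X$, recall that
$B$ contains the short wheels. The sides of a deleted triangle are blocked,
since the rest of its tetrahedron is a short wheel. So a short cycle in a link
of $Y$ that passes through an open edge and a deleted triangle would contain a
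gallery of $X$ through the open edge with both ends blocked. For (B3), suppose
there are three such vertices. Take the subpath between the outer two, and at
each end leave through the blocked side of the forced triangle. This is a
gallery with blocked ends through the open middle vertex.

\medskip
A \emph{piece} at an open edge $vw$ assigns each triangle containing $vw$ to $v$
or to $w$. This says which corner of the triangle is to be cut off. We choose a
random piece as follows. A forced triangle is assigned to the vertex at which
its two open sides meet. The other triangles are split between $v$ and $w$,
uniformly among the splittings in which the two numbers differ by at most $1$.

Fix a link $\lk(v)$. For an open vertex $u$ of the link, let $A_u$ be the random
set of corners at $u$ that the piece assigns to $v$. If a corner $f$ joins two
open vertices $u$ and $u'$, then
$$\Pr[f\in A_u]=\Pr[f\in A_{u'}]=:p_f ,$$
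which is $1$ for a forced triangle and $\frac12$ otherwise. A corner with a
blocked end never lies in $A_u$. Suppose that $u$ has degree $k$ and is not a
side of a forced triangle. Given that $A_u$ contains one specified corner, it
contains another specified corner with probability $q_k$, where
$$q_{2j+1}=q_{2j+2}=\frac{j}{2j+1}\qquad(j\ge0).$$
Note that $q_k$ is nondecreasing and less than $\frac12$. Also $jq_{j+1}$ equals
$\frac{j-1}2$ for odd $j$, and $\frac{j-1}2+\frac1{2(j+1)}$ for even $j$. So if
$J$ is Poisson with mean $c$, then
\begin{equation}
\label{mean}
E[Jq_{J+1}]=\rho(c)<1 .
\end{equation}

A \emph{cluster} at $v$ is a finite tree with a locally injective map to
$\lk(v)$ that sends all vertices to open ones. A vertex of a cluster has
\emph{type} $(u,A)$ if it maps to $u$ and its edges map to the set $A$ of
corners. For a corner $f=u_0u_1$ with open ends, the \emph{branch} beyond $f$ is
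the following random tree, rooted over $u_1$. Sample $A_{u_1}$ conditioned on
containing $f$. For every other corner in $A_{u_1}$, attach an edge over that
corner, followed by an independent branch beyond it. Let $\mu_t$ be the maximum,
over all links and all directed corners, of the expected number of vertices at
depth $t$ in a branch.

\begin{claim}
\label{decay}
There is a constant $\rho_1<1$ such that a.a.s.\ $\mu_t\le\rho_1^t\log^8n$ for
all $t\le g/3$.
\end{claim}
\begin{proof}
Fix $\max\{\rho(c),\frac12\}<\rho_1<1$. We first show that for some constant
$C$, a.a.s.\ every link, every $u_0,u_1$ and every $t\le g/3$ satisfy
\begin{equation}
\label{paths}
\sum\ \prod_{i=1}^tq_{\deg u_i}\le C\rho_1^t\log n ,
\end{equation}
where the sum is over non-backtracking walks $u_0,u_1,\dots,u_{t+1}$ with
$u_1,\dots,u_t$ open.

Explore the link in $Y$ by breadth first search from $u_1$, treating $u_0$ as
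already seen. By (B2), each $u_{i+1}$ in such a walk is a child of $u_i$, and
$\deg u_i$ is one more than the number of children of $u_i$. The search tree is
dominated by a branching process with offspring distribution $B(n,p)$, and $q_k$
is nondecreasing. So the sum in (\ref{paths}) is dominated by the total weight
$W_t$ of generation $t$ in this process. Here the root has weight $1$, and a
vertex of weight $w$ with $J$ children gives each of them weight $wq_{J+1}$.

By (\ref{mean}) there is an $s_0>0$ such that $J\sim B(n,p)$ satisfies
$E\exp(sJq_{J+1})\le\exp(s\rho_1)$ for all $0\le s\le s_0/\rho_1$ and all large
$n$. The weights in generation $t$ are at most $2^{-t}\le\rho_1^t$. It follows
that $\exp(s_0\rho_1^{-t}W_t)$ is a supermartingale, and
$$\Pr[W_t>C\rho_1^t\log n]\le e^{s_0}n^{-s_0C}.$$
For large $C$, a union bound proves (\ref{paths}).

The expected number of vertices at depth $t$ in a branch is given by the same
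sum, with two changes. The last vertex must be open, and the factors at sides of
forced triangles are replaced by other probabilities. By (B3) a walk has at most
two such exceptional vertices. Split the walk at these vertices, apply
(\ref{paths}) to the at most three segments, and use that a.a.s.\ all degrees in
links are at most $\log n$. This gives
$\mu_t=O\bigl((t+1)^2\log^2n\cdot\rho_1^t\log^3n\bigr)$.
\end{proof}

Independent branches occasionally wind all the way around a cycle of the link.
The next claim removes this possibility without changing the distribution of the
pieces. Let $D=\lfloor g/10\rfloor$.

\begin{claim}
\label{clusters}
A.a.s., for every $v$ there are nonnegative rational weights on the clusters at
$v$ of diameter at most $D$, such that the vertices of each type $(u,A)$ have
total weight $\Pr[A_u=A]$.
\end{claim}
\begin{proof}
Let $h=\lfloor D/8\rfloor$. By Claim \ref{decay}, $\mu_h=n^{-\Omega(1)}$. Since
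$\mu_{t+t'}\le\mu_t\mu_{t'}$, branches are almost surely finite and have
expected size $O(\log^8n)$. Give each cluster $T$, of any diameter, the weight
$$m(T)=\prod_{x\in V(T)}\Pr[A_{u(x)}=A(x)]\Big/\prod_{f\in E(T)}p_f ,$$
where $(u(x),A(x))$ is the type of $x$. A cluster has no nontrivial automorphism
over the link. For any vertex $x$ of $T$, the number $m(T)$ is the probability
of obtaining the rooted cluster $(T,x)$ by sampling $A_{u(x)}$ and attaching
independent branches. So $m$ gives each type the correct total weight. In the
same way, the clusters with a marked edge over a corner $f$ have total weight
$p_f$, and after normalization their two halves are independent branches.

Call a cluster \emph{long} if its diameter exceeds $D$. One half of a marked long
cluster has depth at least $h$. So the long clusters marked over $f$ have weight
at most $2p_f\mu_h$.

Call a marked cluster \emph{spare} if each of its halves has depth at most $h$
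and at most $s=\log^{10}n$ vertices. The spare clusters marked over $f$ have
weight at least $p_f/2$. A cluster with a spare marking has fewer than $2s$
edges. Dividing its weight equally among its spare markings, we obtain disjoint
supplies of spare clusters, one for each corner $f$, of weight at least
$p_f/(4s)>2p_f\mu_h$.

Root each long cluster, and cut every edge that leads down to a depth divisible
by $h$. For a cut edge over $f$, take an equal weight from the supply for $f$ and
exchange halves with it. That is, complete each of the two loose ends by the
appropriate half of the spare cluster. The supplies suffice. No vertex is lost or
changes its type, and the new clusters have diameter at most $4h+2\le D$.

This gives real weights on the finitely many clusters of diameter at most $D$.
The constraints are rational, so there is a rational solution.
\end{proof}

\begin{proposition}
\label{walls}
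A.a.s.\ $\tX$ has a $G$-invariant family of walls, in finitely many orbits, with
the following properties.
\begin{enumerate}
\item[(a)] Each wall lies in a connected undistorted subcomplex, on which a
subgroup that preserves the wall acts cocompactly.
\item[(b)] Each lift of an open edge lies in a wall.
\item[(c)] No wall contains two edges of a straight path.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $N$ be a common denominator of all the weights in Claim \ref{clusters}. Take
$N\Pr[P]$ copies of each piece $P$ at each open edge. At each vertex $v$, take
$N$ times its weight in copies of each cluster. The pieces at edges containing
$v$ can be matched bijectively with the cluster vertices at $v$, respecting
types. Each piece then belongs to two clusters, one at each end of its edge.

Form a finite complex $Z\to X$ as follows. Its vertices are the clusters. Each
piece gives an edge between its two clusters, and we call these edges
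\emph{crossed}. Each edge $xx'$ of a cluster gives a triangle, whose sides are
the crossed edges $x$ and $x'$ and a new, uncrossed edge. A crossed edge lies in
exactly one triangle of $Z$ over each triangle of $X$ that contains its image.

The link of a cluster $T$ in $Z$ is $T$ itself, with pendant edges added so that
each vertex of $T$ has full degree. This is a tree $T^+$ of diameter at most
$D+2$. It maps locally injectively to $\lk(v)$, and each of its edges has an
open end. If the map were not injective, a shortest path between two vertices
with the same image would give a cycle of length at most $D+2$ through an open
vertex, against (B2). So $Z\to X$ is an immersion.

Consider a chord at $T$. If it contains a cycle, its angle is at least $1$.
Otherwise some subpath of it joins two distinct vertices of $T^+$ and avoids
$T^+$ in between. With the path in $T^+$ it forms a cycle through an open vertex.
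By (B2) the chord then has length at least $g-D-2$, and so angle at least $1$.
Thus Lemma \ref{convex} applies to every component of $Z$.

Let $\tZ\subset\tX$ be the universal cover of a component, and let $\mathcal W$
be its set of crossed edges. Any triangle of $\tX$ with a side in $\mathcal W$
lies in $\tZ$, and has exactly two sides in $\mathcal W$. So $\mathcal W$ is a
mod $2$ cocycle. As $\tX$ is simply connected, $\mathcal W$ is a wall. Take all
$G$-translates of these walls. Then (a) and (b) hold. If $\mathcal W$ contained
two edges of a straight path, then by Lemma \ref{convex} the subpath from the
first to the second would lie in $\tZ$. Two consecutive edges of it would be at
distance at most $D+2<\lfloor g/3\rfloor$ in a link, a contradiction.
\end{proof}

\section{The Threshold for Coherence}
\label{s:thr}

We use the following two results on groups. In the first, part (i) is Sageev's
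construction and cocompactness theorem \cite{S} (see also \cite{HrW}). Part (ii)
is due to Groves and Manning \cite[Theorems A and D]{GM}, and builds on the work
of Agol \cite{A13} and Wise.

\begin{theorem}[Sageev; Groves and Manning]
\label{gm}
Let $G$ be a hyperbolic group.
\begin{enumerate}
\item[(i)] Suppose that $G$ acts freely and cocompactly on a connected complex,
preserving a family of walls that has finitely many orbits and satisfies
Proposition \ref{walls}(a). Then $G$ acts cocompactly on the dual CAT(0) cube
complex, with quasiconvex hyperplane stabilizers. The vertices of the complex
map equivariantly to vertices of the cube complex, and the distance between two
images is the number of separating walls.
\item[(ii)] If $G$ acts cocompactly on a CAT(0) cube complex with quasiconvex
hyperplane stabilizers, then all cell stabilizers are quasiconvex. If moreover
the cell stabilizers are virtually special, then so is $G$.
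\end{enumerate}
\end{theorem}

Virtually special groups are virtually RFRS (residually finite rationally
solvable) \cite{A08}, so the next theorem applies to them. For hyperbolic
virtually special groups, the equivalence of its last two conditions is an
earlier theorem of Kielak and Linton \cite{KL}.

\begin{theorem}[Fisher, Linton and S\'anchez-Peralta \cite{FLS}]
\label{fls}
For a finitely generated virtually RFRS group $G$ of rational cohomological
dimension at most $2$, the following are equivalent: $G$ is coherent; the second
$\ell^2$-Betti number $b_2^{(2)}(G)$ vanishes; $G$ is virtually free-by-cyclic.
\end{theorem}

\noindent
{\bf Proof of Theorem \ref{special}:} Apply Theorem \ref{gm}(i) to the walls of
Proposition \ref{walls}, and let $H$ be a cell stabilizer. It is quasiconvex,
hence finitely presented. Finitely generated free groups are special, so it
suffices to show that $H$ is free.

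Suppose that $\hX=\tX/H$ contains no core. Then all its finite connected
subcomplexes have free fundamental groups. Being finitely presented, $H$ is a
retract of one of these groups, and so it is free. It remains to rule out a
finite subcomplex $Q\subset\hX$ generated by a core.

We call an edge of $Q$ open if its image in $X$ is. The image of $Q$ is a core,
so it is not contained in $B$. By (B1), $Q$ has an open edge $e$. Let $v$ be an
end of $e$. All degrees in $\lk_Q(v)$ are at least $2$, so $e$ is the midpoint of
a non-backtracking walk of length $2\lfloor g/3\rfloor$ in this link. The walk
projects to a gallery. If both of its halves met blocked edges, then $e$ would be
blocked by Claim \ref{blocked}. So one half has only open vertices, and by (B2)
it is a shortest path in the link in $X$. Its last vertex is an open edge $e'$ of
$Q$ at distance $\lfloor g/3\rfloor$ from $e$ in that link. Now repeat the
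argument at the other end of $e'$.

We obtain an infinite path of open edges in $Q$, whose lift to $\tX$ is straight.
By Proposition \ref{walls}(b) and (c), the ends of an initial segment of length
$m$ are separated by at least $m$ walls. Since $Q$ is finite, the lift stays
within bounded distance of an $H$-orbit. So $H$ has unbounded orbits in the cube
complex. This is impossible for a cell stabilizer. \hfill$\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{threshold}:} The complex $X$ is aspherical, so $G$ has
cohomological dimension at most $2$. If $c<c_2^*$ then $G$ is coherent by Theorem
\ref{subgroups} and virtually special by Theorem \ref{special}. By Theorem
\ref{fls} it is virtually free-by-cyclic. This proves (i).

Let $c>c_2^*$. By Theorem \ref{hom}, $X$ a.a.s.\ contains a set $S$ of triangles
with $|S|>e(S)$. If $G$ is virtually free-by-cyclic, then it has a subgroup $G_1$
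of finite index with a free normal subgroup $F$ such that $G_1/F$ is $\Z$ or
trivial. The cover $\tX/F$ is aspherical, so $H_2(\tX/F;\Q)=0$. Its second
boundary map is therefore an injective map of free modules over the commutative
domain $\Q[G_1/F]$. Restricted to the lifts of $S$, it embeds a free module of
rank $[G:G_1]\,|S|$ into one of rank $[G:G_1]\,e(S)$. This contradiction proves
(ii).

The same restriction, applied to the $\ell^2$-chains of $\tX$, gives
$b_2^{(2)}(G)\ge|S|-e(S)>0$. If also $c<\hat c$, then $G$ is virtually special,
and Theorem \ref{fls} shows that it is not coherent. This proves (iii).
\hfill$\Box$

\section{Concluding Remarks}
\label{s:end}

The inequality $\chi(Q)\le-\epsilon f_2(Q)$ of Section \ref{s:sub} holds for
every core $Q$ immersed in $X$ when $c<c_2^*$. When $c>c_2^*$ it fails, because
$X$ contains a subcomplex of positive Euler characteristic with a core. Thus
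$c_2^*$ is also the sharp threshold for $X$ to have uniformly negative
immersions in this sense.

Several questions remain open.
\begin{itemize}
\item
How far does Theorem \ref{special} extend? We do not expect $\hat c$ to be
optimal. The construction ignores the fact that only the triangles surviving
collapse matter, and it gives all open edges the same weight.
\item
Is $\pi_1(Y)$ residually finite for every constant $c$? Walls cannot answer this
for any range of $c$ in which the group has an infinite subgroup with property
(T).
\item
Is $\pi_1(Y)$ incoherent for every $c>c_2^*$? Its second $\ell^2$-Betti number is
positive throughout this range.
\item
We conjecture that for $c>c_2^*$ the group $\pi_1(Y)$ a.a.s.\ has a nontrivial
finitely generated subgroup with finite abelianization. Does left-orderability
fail at $c_2^*$ as well, or only later?
\end{itemize}

\begin{thebibliography}{99}
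\small
\bibitem{A08} I. Agol, Criteria for virtual fibering, J. Topol. 1 (2008).
\bibitem{A13} I. Agol, The virtual Haken conjecture, Doc. Math. 18 (2013).
\bibitem{AL15} L. Aronshtam and N. Linial, When does the top homology of a random
simplicial complex vanish?, Random Structures Algorithms 46 (2015).
\bibitem{AL16} L. Aronshtam and N. Linial, The threshold for $d$-collapsibility in
random complexes, Random Structures Algorithms 48 (2016).
\bibitem{ALLM} L. Aronshtam, N. Linial, T. {\L}uczak and R. Meshulam,
Collapsibility and vanishing of top homology in random simplicial complexes,
Discrete Comput. Geom. 49 (2013).
\bibitem{As} C. J. Ashcroft, Link conditions for the Haagerup property, arXiv
preprint.
\bibitem{BHK} E. Babson, C. Hoffman and M. Kahle, The fundamental group of random
2-complexes, J. Amer. Math. Soc. 24 (2011).
\bibitem{BH} R. G. Burns and V. W. D. Hale, A note on group rings of certain
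torsion-free groups, Canad. Math. Bull. 15 (1972).
\bibitem{CF} A. E. Costa and M. Farber, The asphericity of random 2-dimensional
complexes, Random Structures Algorithms 46 (2015).
\bibitem{FLS} S. P. Fisher, M. Linton and P. S\'anchez-Peralta, Coherent RFRS
groups, arXiv preprint (2026).
\bibitem{Ge} S. M. Gersten, Reducible diagrams and equations over groups, in:
Essays in Group Theory, Springer, 1987.
\bibitem{GM} D. Groves and J. F. Manning, Hyperbolic groups acting improperly,
Geom. Topol. 27 (2023).
\bibitem{HW08} F. Haglund and D. T. Wise, Special cube complexes, Geom. Funct.
Anal. 17 (2008).
\bibitem{HKP} C. Hoffman, M. Kahle and E. Paquette, Spectral gaps of random graphs
and applications, Int. Math. Res. Not. (2021).
\bibitem{HrW} G. C. Hruska and D. T. Wise, Finiteness properties of cubulated
groups, Compos. Math. 150 (2014).
\bibitem{KL} D. Kielak and M. Linton, Virtually free-by-cyclic groups, Geom.
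Funct. Anal. 34 (2024).
\bibitem{LM} N. Linial and R. Meshulam, Homological connectivity of random
2-complexes, Combinatorica 26 (2006).
\bibitem{LP} N. Linial and Y. Peled, On the phase transition in random simplicial
complexes, Ann. of Math. 184 (2016).
\bibitem{LW} L. Louder and H. Wilton, Uniform negative immersions and the
coherence of one-relator groups, Invent. Math. 236 (2024).
\bibitem{MW} J. P. McCammond and D. T. Wise, Coherence, local quasiconvexity, and
the perimeter of 2-complexes, Geom. Funct. Anal. 15 (2005).
\bibitem{N} A. Newman, Freeness of the random fundamental group, J. Topol. Anal.
12 (2020).
\bibitem{OW} Y. Ollivier and D. T. Wise, Cubulating random groups at density less
than $1/6$, Trans. Amer. Math. Soc. 363 (2011).
\bibitem{S} M. Sageev, Codimension-1 subgroups and splittings of groups,
J. Algebra 189 (1997).
\bibitem{W04} D. T. Wise, Sectional curvature, compact cores, and local
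quasiconvexity, Geom. Funct. Anal. 14 (2004).
\bibitem{W22} D. T. Wise, Coherence, local indicability and nonpositive
immersions, J. Inst. Math. Jussieu 21 (2022).
\end{thebibliography}

\end{document}
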